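\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{The middle eigenvalue of the strain tensor does not control blowup for the Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A solution of the three dimensional Navier-Stokes equation cannot blow up while the positive part of the middle eigenvalue of its strain tensor belongs to $L^1_tL^\infty_x$. The underlying estimate does not involve the viscosity, and Miller asked whether the same criterion holds for the Euler equation. We show that it fails in the classical well-posedness class $C^{1,\alpha}\cap L^2$, for small $\alpha>0$. We construct unforced solutions that blow up at a single point, while the middle eigenvalue is negative in a fixed ball about that point and bounded outside of it. This is a case of a general flexibility theorem: up to an arbitrarily small error, the three rescaled eigenvalues of the strain near an Euler singularity can follow any bounded, uniformly continuous history with enough compression. Consequently no open, frame independent restriction on the ratios of the eigenvalues prevents blowup. The solutions consist of infinitely many weak vortex shells, whose shapes are selected by an approximate controllability argument. We also show that the criterion is true for axisymmetric flows without swirl, and that for smooth solutions the viscosity independent enstrophy bound has no analogue in $L^q$ when $q$ is large.
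\end{abstract}

\section{Introduction}

The motion of an ideal incompressible fluid in $\R^3$ is governed by the Euler equation
\begin{equation} \label{Euler}
\begin{split}
\partial_t u+(u\cdot\nabla)u+\nabla p&=0,\\
\nabla\cdot u&=0,
\end{split}
\end{equation}
for the velocity $u$ and the pressure $p$. Adding $\nu\Delta u$ to the right side of the first line gives the Navier-Stokes equation with viscosity $\nu>0$. We will write $(\nabla u)_{ij}=\partial_ju_i$. The vorticity and the strain tensor are
\begin{equation}
\omega=\nabla\times u,\qquad S=\frac12\left(\nabla u+(\nabla u)^T\right).
\end{equation}
The eigenvalues $\lambda_1\leq\lambda_2\leq\lambda_3$ of $S$ sum to zero, so the local geometry of the flow is decided by the sign of $\lambda_2$. Where $\lambda_2>0$ a fluid element is stretched in a plane, and where $\lambda_2<0$ it is stretched along a single axis.

Only the first of these configurations produces enstrophy. By an identity going back to Betchov \cite{Betchov}, smooth decaying solutions satisfy, for every $\nu\geq0$,
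\begin{equation}
\partial_t\frac12\|\omega\|_{L^2}^2+\nu\|\nabla\omega\|_{L^2}^2=-4\int_{\R^3}\lambda_1\lambda_2\lambda_3 .
\end{equation}
Setting $\lambda_2^+=\max\{\lambda_2,0\}$, it follows that
\begin{equation} \label{EnstrophyBound}
\|\omega(\cdot,T)\|_{L^2}\leq\left\|\omega^0\right\|_{L^2}\exp\left(\int_0^T\|\lambda_2^+(\cdot,t)\|_{L^\infty}\,dt\right);
\end{equation}
see Chae \cite{Chae} and Miller \cite{Miller}. A solution of the Navier-Stokes equation therefore remains smooth past the time $T$ whenever
\begin{equation} \label{Criterion}
\int_0^T\|\lambda_2^+(\cdot,t)\|_{L^\infty}\,dt<+\infty .
\end{equation}
This is one end of a family of scale critical criteria due to Neustupa and Penel \cite{NP} and, independently, to Miller \cite{Miller}.

For the Euler equation, the continuation criteria of Beale, Kato, and Majda \cite{BKM} and of Ponce \cite{Ponce} have the form \eqref{Criterion} with $\omega$ or $S$ in place of $\lambda_2^+$. Because \eqref{EnstrophyBound} holds when $\nu=0$, Miller raised the question of whether \eqref{Criterion} is itself a continuation criterion for the Euler equation \cite[Section 5]{Miller}. In physical terms, the question is whether planar stretching is necessary for the formation of a singularity.

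By a \emph{classical solution} on $[0,T)$ we will mean a solution of \eqref{Euler} with compactly supported vorticity that belongs to $C\left([0,T);C^{1,\alpha}\cap L^2\right)$ for some $0<\alpha<1$. Local existence, uniqueness, and the Beale-Kato-Majda criterion all hold in this class \cite[Chapter 4]{MB}. Our first theorem is that the criterion \eqref{Criterion} does not.

\begin{theorem}[Blowup with a negative middle eigenvalue] \label{IntroNegative}
There exist $0<T<+\infty$, $r_*>0$, and a classical solution of the Euler equation on $[0,T)$ such that
\begin{equation}
\lim_{t\to T}\|\omega(\cdot,t)\|_{L^\infty}=+\infty,
\end{equation}
while $\lambda_2(x,t)<0$ for all $|x|\leq r_*$ and $0\leq t<T$, and, for all $1<q\leq+\infty$,
\begin{equation}
\sup_{0\leq t<T}\|\lambda_2^+(\cdot,t)\|_{L^q(\R^3)}<+\infty .
\end{equation}
\end{theorem}

Blowup for $C^{1,\alpha}$ solutions on $\R^3$ was discovered by Elgindi \cite{Elgindi}, and solutions of finite energy were obtained by Elgindi, Ghoul, and Masmoudi \cite{EGM}. C\'ordoba, Mart\'inez-Zoroa, and Zheng \cite{CMZ} found a different construction, with data smooth away from one point. More recently Shkoller \cite{Shkoller}, Chen \cite{Chen}, and Shao, Wei, Zhang, and Zhang \cite{SWZZ} reached every $\alpha<\frac13$. All of these constructions are based on axisymmetric flows without swirl. We will see in Proposition \ref{Axisymmetric} that \eqref{Criterion} is a valid criterion for such flows, so Theorem \ref{IntroNegative} requires another mechanism. Blowup from smooth data has now been established as well \cite{OpenAI,Zheng,ABC}. We are not aware of a bound on $\lambda_2^+$ for those solutions, and we will return to them at the end of the paper.

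Theorem \ref{IntroNegative} is a special case of our main result, which says that the shape of the strain near an Euler singularity is essentially arbitrary.

\begin{theorem}[The eigenvalues of the strain can be prescribed] \label{IntroSpectrum}
Let $\sigma_1\leq\sigma_2\leq\sigma_3$ be bounded, uniformly continuous functions on $\R$ with
\begin{equation} \label{SigmaConditions}
\sigma_1+\sigma_2+\sigma_3=0,\qquad \sigma_1\leq-2,
\end{equation}
and let $0<\epsilon\leq1$. Then there exist $\delta,T,r_*,M>0$ and a classical solution of the Euler equation on $[0,T)$ such that for all $0\leq t<T$, writing $\rho=T-t+|x|^\delta$,
\begin{align}
\left|\rho\,\lambda_i(x,t)-\sigma_i(\log\rho)\right|&\leq\epsilon &&\text{if }|x|\leq r_*,\quad i=1,2,3, \label{SpectrumInside}\\
|\nabla u(x,t)|&\leq M(1+|x|)^{-3} &&\text{if }|x|\geq r_*. \label{Outside}
\end{align}
Moreover, $\|\omega(\cdot,t)\|_{L^q}\to+\infty$ as $t\to T$ for all $\frac3\delta\leq q\leq+\infty$.
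\end{theorem}

The condition $\sigma_1\leq-2$ restricts only the size of the strain, and not the ratios of its eigenvalues. These may stay near $(-1,-1,2)$, as in Theorem \ref{IntroNegative}. They may stay near $(-1,0,1)$, so that the strain is almost two dimensional at every point near the singularity. They may also wander between different shapes without any periodicity.

Although our singular solutions are only $C^{1,\alpha}$, they limit the estimates that can be true for smooth solutions, with or without viscosity. In particular, the space $L^2$ in \eqref{EnstrophyBound} cannot be replaced by $L^q$ for large $q$, however the exponential is weakened.

\begin{theorem}[The enstrophy bound has no analogue for large exponents] \label{IntroSmooth}
There exist $q<+\infty$ and $\alpha,M>0$ with the following property. For every $N>0$ there are $T'\leq1$, $\nu_0>0$, and a smooth divergence free field $u^0$, with compactly supported vorticity and $\|u^0\|_{C^{1,\alpha}}+\|u^0\|_{H^1}\leq M$, such that for every viscosity $0\leq\nu\leq\nu_0$ the solution with data $u^0$ is smooth on $[0,T']$ and satisfies
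\begin{equation}
\sup_{0\leq t\leq T'}\|\lambda_2^+(\cdot,t)\|_{L^\infty}\leq M,\qquad \|\omega(\cdot,T')\|_{L^q}\geq N.
\end{equation}
\end{theorem}

These results are possible because the set of trace free symmetric matrices with $\lambda_2<0$ is not convex. For instance, the average of $\diag(4,-2,-2)$ and $\diag(-2,4,-2)$ is $\diag(1,1,-2)$. An axial strain whose axis spins rapidly in the horizontal plane will therefore amplify horizontal vorticity just as a planar strain does. The difficulty is that nothing external is available to spin the axis. The amplified vorticity must induce this strain itself, at every scale and at every time.

We will treat this as a control problem. The vorticity will be a sum of weak shells, each of which is carried by the almost linear flow generated by the larger ones. As a shell deforms, the strain it induces at the origin traces out a curve of matrices. The key fact, Proposition \ref{Density}, is that by choosing the shape of the shell we can make this curve approximate any decaying curve allowed by the symmetry. We will choose each shape in response to the deformation that the shell actually undergoes. Errors are then not amplified from one scale to the next, and no stability analysis is needed.

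Section 2 describes the histories of the strain matrix that we can realize. Section 3 solves the control problem for one shell, and section 4 estimates a superposition of shells. In section 5 we will construct the solution by a fixed point argument. In section 6 we will deduce the three theorems above, and compare them with the axisymmetric case and with the toy model in \cite{Miller}.

\begin{remark}
Several ingredients come from earlier work. Vorticity spread over many scales induces an almost linear flow near the origin; this is central in the work of Kiselev and \v{S}ver\'ak \cite{KS} and of Elgindi \cite{Elgindi}, and the variable $T-t+|x|^\delta$ comes from Elgindi's model. A cascade of weak vortices, constructed backwards from the singular time, is the idea of \cite{CMZ}. Schauder's theorem is used to construct singular Euler profiles in \cite{SWZZ}, and conditions at both ends of the time interval are used to suppress growing modes in \cite{ABC}. What is new here, as far as we know, is the controllability of the induced strain and its use as a feedback law.

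Our exponent $\alpha$ is small and not explicit. We do not decide whether \eqref{Criterion} prevents blowup from $C^\infty$ initial data.
\end{remark}

\section{Admissible histories of the strain}

We will write $x=(x_h,x_3)$ with $x_h\in\R^2$. The operator norm of a matrix will be denoted by $|A|$, and the H\"older seminorm in the space variable by $[f]_\gamma$. A $3\times3$ matrix $A$ will be called block diagonal if it has the form $\diag(A_h,A_{33})$ with $A_h$ a $2\times2$ matrix. Let $\mathbb B$ be the space of symmetric, trace free, block diagonal matrices. An element of $\mathbb B$ is determined by $A_h$.

\begin{definition}[Admissible history]
A function $D\in C^2(\R;\mathbb B)$, with $D,D',D''$ bounded, is admissible if there are $c_0>0$, $C_0\geq1$, and $\mu>1$ such that
\begin{equation} \label{Gap}
D_h(s)-D_{33}(s)I_2\geq c_0I_2\qquad\text{for all }s,
\end{equation}
and every solution of $\xi'=\left(D(s)+D_{33}(s)I_3\right)\xi$ satisfies
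\begin{equation} \label{Decay}
|\xi(s_2)|\leq C_0e^{-\mu(s_2-s_1)}|\xi(s_1)|\qquad\text{for all }s_1\leq s_2.
\end{equation}
\end{definition}

The first condition says that the vertical direction is the most strongly compressed. The second will ensure that horizontal vorticity is amplified faster than $(T-t)^{-1}$. Sections 3 to 5 are devoted to the proof of the following theorem.

\begin{theorem}[Blowup with a prescribed strain] \label{Prescribed}
Let $D$ be admissible and let $\epsilon>0$. Then there exist $\delta,T,r_*,M>0$, with $T\leq1$, and a classical solution of the Euler equation on $[0,T)$, whose vorticity is supported in a fixed ball, such that \eqref{Outside} holds and, with $\rho=T-t+|x|^\delta$,
\begin{equation} \label{MatrixInside}
\left|\rho\,\nabla u(x,t)-D(\log\rho)\right|\leq\epsilon\qquad\text{for }|x|\leq r_*,\quad0\leq t<T.
\end{equation}
\end{theorem}

A classical averaging argument shows that admissibility places no restriction on the ratios of the eigenvalues.

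\begin{proposition}[Every spectrum has an admissible history] \label{Rotation}
Let $\sigma_i$ and $\epsilon$ be as in Theorem \ref{IntroSpectrum}. There is an admissible $D$ such that, for all $s$, the ordered eigenvalues of $D(s)$ differ from $\sigma_1(s),\sigma_2(s),\sigma_3(s)$ by at most $\epsilon$.
\end{proposition}

\begin{proof}
Let $\theta=\epsilon/4$. We mollify the $\sigma_i$, which preserves their order and \eqref{SigmaConditions}, and then add $(-2\theta,\theta,\theta)$. At the cost of an error at most $\epsilon$, we may therefore assume that the $\sigma_i$ have bounded derivatives of every order, that $\sigma_2-\sigma_1\geq3\theta$, and that $m=-\sigma_1/2\geq1+\theta$. Let $b=(\sigma_3-\sigma_2)/2$, and for a large constant $\kappa$ set
\begin{equation}
D_h(s)=m(s)I_2+b(s)J(\kappa s),\qquad
J(\phi)=\begin{pmatrix}\cos\phi&\sin\phi\\ \sin\phi&-\cos\phi\end{pmatrix}.
\end{equation}
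The eigenvalues of $D_h$ are $\sigma_2$ and $\sigma_3$, and $D_{33}=-2m=\sigma_1$. Hence \eqref{Gap} holds.

The equation for $\xi$ splits into $\xi_3'=-4m\xi_3$ and $\xi_h'=-m\xi_h+bJ(\kappa s)\xi_h$. Define
\begin{equation}
\Lambda=|\xi_h|^2-\frac{2b}{\kappa}\,\xi_h\cdot J\left(\kappa s-\frac\pi2\right)\xi_h=\left(1+O(\kappa^{-1})\right)|\xi_h|^2 .
\end{equation}
Because $J'(\phi-\frac\pi2)=J(\phi)$, the oscillating terms of order one cancel when we differentiate, and $\Lambda'=\left(-2m+O(\kappa^{-1})\right)|\xi_h|^2$. For large $\kappa$ we find that $\Lambda'\leq-(2+\theta)\Lambda$, which gives \eqref{Decay} with $\mu=1+\theta/2$ and $C_0=2$.
\end{proof}

From now until the end of section 5, we will fix an admissible $D$ and $\epsilon>0$, and set
\begin{equation} \label{Constants}
\begin{aligned}
\beta&=\min\left\{\frac14,\frac{\mu-1}{3}\right\},&\qquad K&=10\left(1+\sup|D|\right),\\
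\eta&=\min\left\{\frac\epsilon2,\frac{c_0}8,\frac{\beta}{4C_0}\right\},&\gamma&=\frac{\beta}{8K}.
\end{aligned}
\end{equation}
Unless we say otherwise, $C$ will denote a constant that depends only on $D$ and $\epsilon$. The strain that we wish to produce is
\begin{equation}
B(\rho)=\frac{D(\log\rho)}{\rho},\qquad\text{and}\qquad\left|B^{(j)}(\rho)\right|\leq C\rho^{-1-j}\quad\text{for }j=0,1,2.
\end{equation}
We will need to know that admissibility survives a small relative error.

\begin{lemma}[Perturbed histories] \label{Perturbed}
Let $R>0$, and let $a:[1,\infty)\to\R^{3\times3}$ be measurable, trace free, and block diagonal, with $|za(z)-D(\log(Rz))|\leq2\eta$. Then
\begin{equation} \label{aBounds}
|a(z)|\leq\frac Kz,\qquad\frac12\left(a_h+a_h^T\right)-a_{33}I_2\geq\frac{c_0}{2z}I_2,
\end{equation}
and every solution of $\xi'=\left(a^T+a_{33}I_3\right)\xi$ satisfies
\begin{equation} \label{aDecay}
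|\xi(z_2)|\leq C_0\left(z_2/z_1\right)^{-1-2\beta}|\xi(z_1)|\qquad\text{for }1\leq z_1\leq z_2.
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{aBounds} follow from \eqref{Gap} and \eqref{Constants}. In the variable $s=\log(Rz)$, the coefficient matrix of the equation differs from $D+D_{33}I_3$ by at most $4\eta$. Duhamel's formula and Gr\"onwall's inequality then give \eqref{Decay} with $\mu$ replaced by $\mu-4C_0\eta\geq1+2\beta$.
\end{proof}

\section{The strain induced by a single vortex shell}

In this section we will study a shell that is carried passively by a linear flow. The variable $z\geq1$ is a rescaled time that runs backwards, with $z=1$ the time of blowup, so that particles obey $x'=-a(z)x$. A transported scalar that equals $\Psi$ at $z=1$ is given by $\Psi(G(z)^Tx)$, where
\begin{equation} \label{GEquation}
G'=a^TG,\qquad G(1)=I_3.
\end{equation}

\begin{definition}[Deformations and shapes]
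Let $\mathcal G$ be the set of solutions $G$ of \eqref{GEquation} on $[1,\infty)$ for which $a$ is measurable, trace free, block diagonal, and satisfies \eqref{aBounds}, and for which
\begin{equation} \label{GDecay}
|G_{33}(z)G(z)|\leq C_0z^{-1-2\beta}.
\end{equation}
Let $\mathcal P$ be the space of real functions $\Psi\in C_c^\infty(\R^3\setminus\{0\})$ such that
\begin{equation}
\Psi(-x_h,x_3)=\Psi(x),\qquad\Psi(x_h,-x_3)=-\Psi(x).
\end{equation}
\end{definition}

Every $G\in\mathcal G$ is block diagonal, with $G_{33}>0$ and $|G|,|G^{-1}|\leq z^K$. With the topology of locally uniform convergence, $\mathcal G$ is a compact metrizable space. Indeed, along a subsequence of any sequence the $G$ converge locally uniformly and the $a$ converge weakly-$*$ in $L^\infty$. The equation \eqref{GEquation}, the convex constraints \eqref{aBounds}, and the bound \eqref{GDecay} all pass to the limit.

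Let $\psi(x)=\Psi(G^Tx)$. The function $G_{33}x_3$ is also transported, so the cross product of the two gradients,
\begin{equation} \label{ModelShell}
\Omega^0=G_{33}\nabla\psi\times e_3,
\end{equation}
is advected and stretched like a vorticity. The velocity that it induces is $G_{33}\left(\psi e_3+\nabla\partial_3(-\Delta)^{-1}\psi\right)$. If $\Psi\in\mathcal P$, then $\psi$ vanishes near the origin. Writing $\Psi(x)=\int\hat\Psi(\xi)e^{ix\cdot\xi}d\xi$, we find that the gradient of this velocity at the origin is
\begin{equation} \label{Response}
\mathcal K_G\Psi(z)=-G_{33}(z)^2\int_{\R^3}\frac{G(z)\xi\otimes G(z)\xi}{|G(z)\xi|^2}\,i\xi_3\hat\Psi(\xi)\,d\xi .
\end{equation}
This matrix is real, symmetric, and trace free. It is block diagonal because $\xi_3\hat\Psi$ is even in $\xi_3$.

Let $\mathcal E$ be the Banach space of continuous functions $H:[1,\infty)\to\mathbb B$ such that $z^{1+\beta}H(z)\to0$ as $z\to\infty$, with the norm
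\begin{equation}
\|H\|_{\mathcal E}=\sup_{z\geq1}z^{1+\beta}|H(z)|.
\end{equation}
By \eqref{GDecay}, we have $|\mathcal K_G\Psi(z)|\leq C_0z^{-1-2\beta}\|\xi_3\hat\Psi\|_{L^1}$. It follows that $\mathcal K_G\Psi\in\mathcal E$, and that for fixed $\Psi$ the map $G\mapsto\mathcal K_G\Psi$ is continuous from $\mathcal G$ to $\mathcal E$.

\begin{proposition}[Approximate controllability of the induced strain] \label{Density}
For every $G\in\mathcal G$, the subspace $\mathcal K_G\mathcal P$ is dense in $\mathcal E$.
\end{proposition}

\begin{proof}
By the Riesz representation theorem, every bounded linear functional on $\mathcal E$ has the form
\begin{equation}
H\mapsto\int_{[1,\infty)}\tr\left(P(z)H_h(z)\right)z^{1+\beta}\,dm(z),
\end{equation}
where $m$ is a finite positive measure and $P$ is a bounded Borel function whose values are symmetric $2\times2$ matrices. Suppose that this functional vanishes on $\mathcal K_G\mathcal P$. By the Hahn-Banach theorem, it is enough to show that $P=0$ almost everywhere with respect to $m$. For $\xi\neq0$, define
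\begin{equation}
h(\xi)=\int_{[1,\infty)}G_{33}^2\,\frac{G_h\xi_h\cdot PG_h\xi_h}{|G_h\xi_h|^2+G_{33}^2\xi_3^2}\,z^{1+\beta}\,dm(z).
\end{equation}
The integrand is bounded, by \eqref{GDecay}. Therefore $h$ is bounded and continuous on $\R^3\setminus\{0\}$. It is even in $\xi_h$ and in $\xi_3$, and $h(e_3)=0$.

We will first show that $h=0$. By \eqref{Response} and Fubini's theorem,
\begin{equation} \label{Annihilate}
\int_{\R^3}\xi_3h(\xi)\hat\Psi(\xi)\,d\xi=0
\end{equation}
for all $\Psi\in\mathcal P$. Test functions with any of the other three parities in $x_h$ and $x_3$ satisfy \eqref{Annihilate} by symmetry, so it holds for all $\Psi\in C_c^\infty(\R^3\setminus\{0\})$. The Fourier transform of the tempered distribution $\xi_3h$ is thus supported at the origin, and $\xi_3h$ is a polynomial. A polynomial bounded by a multiple of $|\xi_3|$ is a multiple of $\xi_3$. Hence $h$ is constant, and the constant is $h(e_3)=0$.

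Next we fix a unit vector $e\in\R^2$, and set $k(z)=G_h(z)e$ and $\theta(z)=G_{33}(z)^2/|k(z)|^2$. Then $\theta(1)=1$, and by \eqref{aBounds},
\begin{equation}
(\log\theta)'=2a_{33}-2\frac{k\cdot a_hk}{|k|^2}\leq-\frac{c_0}z,
\end{equation}
so $\theta$ is a homeomorphism from $[1,\infty)$ onto $(0,1]$. The signed measure $d\tilde m=\theta\,(k\cdot Pk)\,z^{1+\beta}dm$ is finite, again by \eqref{GDecay}. For $|b|<1$ we have
\begin{equation}
0=h(e,b)=\int\frac{d\tilde m}{1+b^2\theta}=\sum_{j=0}^\infty\left(-b^2\right)^j\int\theta^j\,d\tilde m .
\end{equation}
All of the moments of the push-forward of $\tilde m$ by $\theta$ must vanish. By the Weierstrass approximation theorem this push-forward is zero, and so $\tilde m=0$. We conclude that $e\cdot G_h^TPG_he=0$ almost everywhere with respect to $m$. Applying this to three pairwise independent vectors $e$ gives $G_h^TPG_h=0$, and therefore $P=0$, almost everywhere.
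\end{proof}

The curves that we will need to approximate are, for $0<R\leq1$,
\begin{equation} \label{Target}
H_R(z)=-R^2B'(Rz)=z^{-2}\left(D-D'\right)(\log R+\log z).
\end{equation}
By compactness, finitely many shapes suffice for all of these at once.

\begin{corollary}[A feedback law for the shape] \label{Feedback}
There exist $\Psi^1,\dots,\Psi^{j_0}\in\mathcal P$, and for every $0<R\leq1$ a continuous map $G\mapsto\Psi[G,R]$ from $\mathcal G$ into the convex hull of $\Psi^1,\dots,\Psi^{j_0}$, such that
\begin{equation}
\left\|\mathcal K_G\Psi[G,R]-H_R\right\|_{\mathcal E}\leq\frac{\beta\eta}{16}.
\end{equation}
\end{corollary}

\begin{proof}
The functions $H_R$ are uniformly Lipschitz and bounded by $Cz^{-2}$, so their closure $\mathcal H$ in $\mathcal E$ is compact. For each $\Psi\in\mathcal P$, the set of pairs $(G,H)$ with $\|\mathcal K_G\Psi-H\|_{\mathcal E}<\beta\eta/16$ is open in $\mathcal G\times\mathcal H$. By Proposition \ref{Density}, these sets cover $\mathcal G\times\mathcal H$. Take a finite subcover, indexed by $\Psi^1,\dots,\Psi^{j_0}$, and a subordinate continuous partition of unity $\chi_j$. Because $\mathcal K_G$ is linear, $\Psi[G,R]=\sum_j\chi_j(G,H_R)\Psi^j$ has the required property.
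\end{proof}

We will fix these shapes, and a number $L>1$ such that they are all supported in the interior of the annulus
\begin{equation}
\mathcal A=\left\{y\in\R^3:L^{-1}\leq|y|\leq L\right\}.
\end{equation}
The shapes and $L$ may be very large, but they depend only on $D$ and $\epsilon$. We will compensate for their size by using many shells, each with a small amplitude $\delta$.

\section{Superposition of shells}

Let $\delta>0$ satisfy $\delta\leq\min\{\gamma/2,\eta/K\}$ and $L^\delta\leq2$. It will be decreased finitely many times, and the constants $C$ will never depend on it. We will take $T=\delta$, and regard all fields as functions of $x$ and of the remaining time $\tau=T-t\in[0,T]$. For $x\neq0$, define
\begin{equation}
R(x)=\min\{|x|,1\}^\delta,\qquad\rho(x,\tau)=R(x)+\tau,\qquad W(x,\tau)=\frac{R^\beta}{\rho^{1+\beta}}\leq\frac1\rho .
\end{equation}
For integers $n\geq0$, define
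\begin{equation}
r_n=e^{-n},\qquad R_n=r_n^\delta,\qquad z_n(\tau)=1+\frac\tau{R_n},\qquad W_n(\tau)=\frac{z_n^{-1-\beta}}{R_n},
\end{equation}
so that $W_n$ is the value of $W$ on the sphere $|x|=r_n$. The derivative of $\log W$ with respect to $\log R$ lies in $[-1,1]$, and so
\begin{equation} \label{SlowWeight}
d_n(x)^\delta\leq\frac{W_n(\tau)}{W(x,\tau)}\leq d_n(x)^{-\delta},\qquad\text{where}\quad d_n(x)=\min\left\{\frac{|x|}{r_n},\frac{r_n}{|x|}\right\}.
\end{equation}
A vector field $v$ will be called symmetric if $v(Qx)=Qv(x)$ for $Q=\diag(1,1,-1)$ and for $Q=\diag(-1,-1,1)$. A symmetric field is odd, and its gradient is block diagonal on the plane $x_3=0$.

\begin{definition}[Trial velocities]
Let $\mathcal V$ be the set of bounded, continuous $v:\R^3\times[0,T]\to\R^3$ such that, for each $\tau$, the field $v(\cdot,\tau)$ is symmetric, is $C^1$ and divergence free away from the origin, and satisfies
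\begin{align}
\left|\nabla v(x,\tau)-B(\rho(x,\tau))+B(1+\tau)\right|&\leq\frac{\eta}{\rho(x,\tau)}, \label{V1}\\
\left|\nabla v(x,\tau)-\nabla v(x',\tau)\right|&\leq\sqrt\delta\,W(x,\tau)\left(\frac{|x-x'|}{|x|}\right)^\gamma \label{V2}
\end{align}
whenever $x\neq0$ and $|x-x'|\leq|x|/2$.
\end{definition}

We give $\mathcal V$ the topology of uniform convergence. By \eqref{V2} and interpolation, $\nabla v$ is continuous on $(\R^3\setminus\{0\})\times[0,T]$, and convergence in $\mathcal V$ implies locally uniform convergence of the gradients on this set. In the same way we see that $\mathcal V$ is a closed, convex subset of the Banach space of bounded continuous fields. Because $|B(1+\tau)|\leq K/10$ and $T\leq\eta/K$, the bound \eqref{V1} implies that
\begin{equation} \label{InnerRegion}
|\rho\,\nabla v-D(\log\rho)|\leq2\eta\qquad\text{wherever }R(x)\leq\eta/K.
\end{equation}

We will now give conditions under which a sum of shells belongs to $\mathcal V$.

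\begin{definition}[Families of shells]
A family of shells with constant $C_1\geq1$ is a sequence of continuous, divergence free fields $\omega_n$ on $\R^3\times[0,T]$, $n\geq0$, such that the velocities $u_n=\nabla\times(-\Delta)^{-1}\omega_n$ are symmetric, and
\begin{equation} \label{Shell}
\begin{split}
\supp\omega_n(\cdot,\tau)&\subset\left\{|x|\leq C_1z_n^Kr_n\right\},\\
[\omega_n(\cdot,\tau)]_\gamma&\leq C_1\frac\delta{R_n}z_n^{-1-2\beta}\left(\frac{z_n^K}{r_n}\right)^\gamma .
\end{split}
\end{equation}
The family is calibrated if, for all $n$ and $\tau$,
\begin{equation} \label{Calibrated}
\left|\nabla u_n(0,\tau)+\delta R_nB'(R_n+\tau)\right|\leq\frac{\beta\eta}8\,\delta W_n(\tau).
\end{equation}
\end{definition}

We will use the following standard estimates for the Biot-Savart law; see \cite[Chapter 4]{MB}. If $\omega\in C^\gamma(\R^3)$ is supported in $\{|x|\leq\ell\}$ and $u=\nabla\times(-\Delta)^{-1}\omega$, then, with constants depending only on $\gamma$,
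\begin{equation} \label{Potential}
\begin{gathered}
{[\nabla u]_\gamma}\leq C[\omega]_\gamma,\qquad
|\nabla^ju(x)|\leq\frac{C[\omega]_\gamma\,\ell^{1+\gamma-j}}{(1+|x|/\ell)^{2+j}} .
\end{gathered}
\end{equation}
The second estimate holds for all $x$ when $j=0,1$, and for $|x|\geq2\ell$ when $j=2$.

\begin{lemma}[The velocity of one shell] \label{OneShell}
For a family of shells with constant $C_1$, there is a constant $C$, depending also on $C_1$, such that for $x\neq0$ and $|x-x'|\leq|x|/2$,
\begin{align}
\|u_n\|_{L^\infty}\leq Ce^{-n/2},\qquad\|\nabla u_n\|_{L^\infty}&\leq C\delta W_nz_n^{-\beta/2}, \label{ShellSup}\\
\left|\nabla u_n(x)-\mathbf 1_{\{|x|\leq r_n\}}\nabla u_n(0)\right|&\leq C\delta W_nd_n(x)^\gamma, \label{ShellStep}\\
\left|\nabla u_n(x)-\nabla u_n(x')\right|&\leq C\delta W_nd_n(x)^\gamma\left(\frac{|x-x'|}{|x|}\right)^\gamma. \label{ShellHolder}
\end{align}
Furthermore, all of the $\omega_n$ are supported in a fixed ball.
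\end{lemma}

\begin{proof}
Let $\ell=C_1z_n^Kr_n\geq r_n$. Since $3K\gamma\leq\beta/2$, it follows from \eqref{Shell} that
\begin{equation}
b:=[\omega_n]_\gamma\,\ell^{2\gamma}r_n^{-\gamma}\leq C\delta W_nz_n^{-\beta/2}.
\end{equation}
By \eqref{Potential}, we have $|\nabla u_n|\leq Cb$ and $|u_n|\leq Cb\ell\leq C\ell/R_n$. Because $z_n\leq2/R_n$ and $(K+1)\delta\leq\frac12$, we also have $\ell\leq\ell/R_n\leq Ce^{-n/2}$. This proves \eqref{ShellSup} and the statement about the supports.

If $|x|\leq4\ell$, then $[\omega_n]_\gamma|x|^\gamma\leq Cb\,d_n(x)^\gamma$. The H\"older estimate in \eqref{Potential} therefore gives \eqref{ShellStep} for $|x|\leq r_n$, and \eqref{ShellHolder} for $|x|\leq4\ell$. If $|x|>r_n$, then
\begin{equation}
[\omega_n]_\gamma\,\ell^\gamma\left(1+|x|/\ell\right)^{-3}\leq[\omega_n]_\gamma\,\ell^{2\gamma}|x|^{-\gamma}=b\,d_n(x)^\gamma .
\end{equation}
The pointwise estimates in \eqref{Potential}, with $j=1$ and $j=2$ respectively, give \eqref{ShellStep} for $|x|>r_n$ and \eqref{ShellHolder} for $|x|>4\ell$.
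\end{proof}

\begin{proposition}[Calibrated shells sum to a trial velocity] \label{Sum}
If $\delta$ is small enough, depending on $D$, $\epsilon$, and $C_1$, then for every calibrated family with constant $C_1$, the sum $u=\sum_{n\geq0}u_n$ belongs to $\mathcal V$.
\end{proposition}

\begin{proof}
The series converges uniformly by \eqref{ShellSup}. From \eqref{SlowWeight} and $\delta\leq\gamma/2$, we find that
\begin{equation}
\sum_{n\geq0}W_nd_n(x)^\gamma\leq W(x,\tau)\sum_{n\geq0}d_n(x)^{\gamma/2}\leq CW(x,\tau).
\end{equation}
By \eqref{ShellStep}, the series of gradients converges locally uniformly away from the origin, and
\begin{equation} \label{MainTerm}
\Big|\nabla u(x,\tau)-\sum_{r_n\geq|x|}\nabla u_n(0,\tau)\Big|\leq\frac{C\delta}\rho .
\end{equation}
Summing \eqref{ShellHolder} gives \eqref{V2} with $C\delta$ in place of $\sqrt\delta$, so \eqref{V2} holds for small $\delta$.

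It remains to prove \eqref{V1}. If $|x|>1$, then $\rho=1+\tau$ and the sum in \eqref{MainTerm} is empty, so there is nothing more to do. Suppose that $r_{N+1}<|x|\leq r_N$. For $n\leq N$ we have $R_n+\tau\geq\rho$, so $W_n\leq\min\{R_n^\beta\rho^{-1-\beta},R_n^{-1}\}$. Summing two geometric series, over $R_n\leq\rho$ and over $R_n>\rho$, we obtain
\begin{equation} \label{WeightSum}
\sum_{n=0}^N\delta W_n\leq\left(\frac{\delta}{1-e^{-\beta\delta}}+\frac{\delta}{1-e^{-\delta}}\right)\frac1\rho\leq\frac4{\beta\rho}.
\end{equation}
Since $R_{n+1}=e^{-\delta}R_n$, Taylor's theorem gives
\begin{equation}
\left|B(R_{n+1}+\tau)-B(R_n+\tau)+\delta R_nB'(R_n+\tau)\right|\leq\frac{C\delta^2R_n}{(R_n+\tau)^2}\leq C\delta^2W_n .
\end{equation}
We combine this with \eqref{Calibrated} and sum over $n\leq N$. The sum telescopes, and by \eqref{WeightSum},
\begin{equation}
\Big|\sum_{n=0}^N\nabla u_n(0,\tau)-B(R_{N+1}+\tau)+B(1+\tau)\Big|\leq\frac{\eta}{2\rho}+\frac{C\delta}\rho .
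\end{equation}
Finally, $|B(R_{N+1}+\tau)-B(\rho)|\leq C\delta/\rho$ because $R_{N+1}<R(x)\leq R_N$. Together with \eqref{MainTerm}, this proves \eqref{V1} for small $\delta$.
\end{proof}

\begin{corollary}[Trial velocities exist] \label{Nonempty}
If $\delta$ is small enough, then $\mathcal V$ is not empty.
\end{corollary}

\begin{proof}
For every $A\in\mathbb B$ we have $\nabla\times(Ax\times x)=3Ax$. Let $\chi$ be a smooth radial function supported in the unit ball and equal to one near the origin, and set
\begin{equation}
u_n(x,\tau)=-\frac{\delta R_n}3\,\nabla\times\Big(\chi(x/r_n)\,\big(B'(R_n+\tau)x\big)\times x\Big).
\end{equation}
These fields are symmetric, and the left side of \eqref{Calibrated} vanishes. Because $|R_nB'(R_n+\tau)|\leq Cz_n^{-2}/R_n$, their curls satisfy \eqref{Shell} with a constant independent of $\delta$. Proposition \ref{Sum} applies.
\end{proof}

\section{Blowup with a prescribed strain}

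In this section we will associate to every $v\in\mathcal V$ a calibrated family of shells that is advected and stretched by $v$. A fixed point of the resulting map on $\mathcal V$ will solve the Euler equation. All of the constants will be independent of $v$ and $n$.

We start with the flow of $v$, run backwards from the time of blowup:
\begin{equation}
\partial_\tau X(y,\tau)=-v(X(y,\tau),\tau),\qquad X(y,0)=y\neq0.
\end{equation}
For $y\in\mathcal A$ we will write $X_n(y,\tau)=X(r_ny,\tau)$. When $n$ is fixed, we will use $z=z_n(\tau)$ in place of $\tau$. It ranges over $[1,Z_n]$, where $Z_n=1+T/R_n$.

\begin{lemma}[Polynomial distortion] \label{Flow}
The flow is defined on $[0,T]$ and never reaches the origin. Each $X(\cdot,\tau)$ is a volume preserving $C^1$ diffeomorphism of $\R^3\setminus\{0\}$ onto its image. For $y\in\mathcal A$,
\begin{equation} \label{Distortion}
L^{-1}z^{-K}\leq\frac{|X_n(y,\tau)|}{r_n}\leq Lz^K,\qquad\left|\nabla X(r_ny,\tau)^{\pm1}\right|\leq z^K .
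\end{equation}
\end{lemma}

\begin{proof}
By \eqref{V1}, we have $|\nabla v|\leq K/(5\rho)$. Since $v(0,\tau)=0$ and $\rho(\theta x,\tau)\geq\theta^\delta\rho(x,\tau)$ for $0<\theta\leq1$, integrating along a ray gives $|v|\leq K|x|/(4\rho)$. As long as $X\neq0$, it follows that $|\partial_\tau R(X)|\leq K\delta/4\leq\frac12$, and so
\begin{equation}
\rho(X(y,\tau),\tau)\geq R(y)+\frac\tau2 .
\end{equation}
In particular $\partial_\tau\log|X|$ is bounded along each trajectory, which therefore stays in the region where $v$ is $C^1$ and divergence free. This proves the first two statements. For $y\in\mathcal A$ we have $R(r_ny)\geq R_n/2$, and so $\rho(X_n,\tau)\geq R_nz/2$. Both $|\partial_z\log|X_n||$ and $R_n|\nabla v(X_n,\tau)|$ are then at most $K/z$, and integrating gives \eqref{Distortion}.
\end{proof}

Next we will identify the linear flow that the $n$-th shell sees. With $\tau=R_n(z-1)$, define for all $z\geq1$
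\begin{equation}
a_n(z)=\begin{cases}
R_n\nabla v(r_ne_1,\tau)&\text{if }R_n\leq\eta/K\text{ and }z\leq Z_n,\\
R_nB(R_n+\tau)&\text{otherwise.}
\end{cases}
\end{equation}
By symmetry and \eqref{InnerRegion}, $a_n$ satisfies the hypotheses of Lemma \ref{Perturbed} with $R=R_n$. Let $G_n$ solve \eqref{GEquation} with $a=a_n$, and write $g_n=(G_n)_{33}$. The columns of $g_nG_n$ solve the equation in Lemma \ref{Perturbed}, so $G_n\in\mathcal G$. The difference between the true velocity gradient along the shell and its linear model is
\begin{equation}
E_n(y,z)=R_n\nabla v(X_n(y,\tau),\tau)-a_n(z).
\end{equation}

\begin{lemma}[Each shell sees an almost linear flow] \label{AlmostLinear}
We have
\begin{equation}
\int_1^{Z_n}\|E_n(\cdot,z)\|_{C^\gamma(\mathcal A)}\,dz\leq C\sqrt\delta .
\end{equation}
\end{lemma}

\begin{proof}
Fix $z$. The point $r_ne_1$ and the set $X_n(\mathcal A,\tau)$ lie in the annulus $\mathcal O=\{x:d_n(x)\geq L^{-1}z^{-K}\}$. On $\mathcal O$ we have $R_nW\leq2z^{-1-\beta+K\delta}$ by \eqref{SlowWeight}, and $K\delta\leq\beta/16$. Any two points of $\mathcal O$ are joined by a chain in $\mathcal O$ of at most $C(1+\log z)$ steps, to each of which \eqref{V2} applies. Using such a chain when $|x-x'|>|x|/2$, and \eqref{V2} itself otherwise, we find that for all $x,x'\in\mathcal O$,
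\begin{equation}
R_n|\nabla v(x,\tau)-\nabla v(x',\tau)|\leq C\sqrt\delta\,z^{-1-\beta/2}\min\left\{1,\frac{|x-x'|}{|x|}\right\}^\gamma .
\end{equation}
Points $y,y'\in\mathcal A$ are joined by a path in $\mathcal A$ of length at most $C|y-y'|$. By \eqref{Distortion}, their images $x,x'$ under $X_n$ satisfy $|x-x'|/|x|\leq Cz^{2K}|y-y'|$. Since $2K\gamma=\beta/4$, we conclude that
\begin{equation}
R_n\left\|\nabla v(X_n(\cdot,\tau),\tau)-\nabla v(r_ne_1,\tau)\right\|_{C^\gamma(\mathcal A)}\leq C\sqrt\delta\,z^{-1-\beta/4}.
\end{equation}
This proves the lemma when $R_n\leq\eta/K$. When $R_n>\eta/K$, the error contains the additional term $R_n\nabla v(r_ne_1,\tau)-a_n(z)$. This term is independent of $y$ and bounded by $2K$, and the interval of integration has length $T/R_n\leq K\delta/\eta$.
\end{proof}

We can now define the shells. Let $\Psi_n=\Psi[G_n,R_n]$ be the shape given by Corollary \ref{Feedback}. Define $C^1$ functions $\psi_n$ and $\zeta$, constant along trajectories, by
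\begin{equation}
\psi_n(X_n(y,\tau),\tau)=\frac{\delta r_n}{R_n}\,g_n(Z_n)\Psi_n(y),\qquad\zeta(X(y,\tau),\tau)=X(y,T)\cdot e_3,
\end{equation}
and use them as Clebsch potentials:
\begin{equation} \label{Clebsch}
\omega_n=\nabla\psi_n\times\nabla\zeta=\nabla\times(\psi_n\nabla\zeta).
\end{equation}
Both $\psi_n$ and $\omega_n$ are extended by zero outside of $X_n(\mathcal A,\tau)$. Note that $\psi_n$ is prescribed at the time of blowup, which gives the shell its shape. On the other hand $\zeta$ is prescribed at the initial time, where it equals $x_3$. The initial vorticity is therefore exactly horizontal, and has no component in the direction that is amplified backwards in time.

To compare shells, we will use an elementary observation. If two functions $\Omega,\tilde\Omega\in C^\gamma(\R^3)$ vanish outside of the images of two maps $Y,\tilde Y:\mathcal A\to\R^3$, respectively, then
\begin{equation} \label{Compare}
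\|\Omega-\tilde\Omega\|_{L^\infty}\leq\sup_{\mathcal A}|\Omega\circ Y-\tilde\Omega\circ\tilde Y|+\left([\Omega]_\gamma+[\tilde\Omega]_\gamma\right)\sup_{\mathcal A}|Y-\tilde Y|^\gamma .
\end{equation}
At a point of the form $Y(y)$ or $\tilde Y(y)$ this is the triangle inequality, and at all other points both functions vanish.

\begin{proposition}[The transported shells are calibrated] \label{Transported}
The fields \eqref{Clebsch} form a family of shells, with a constant $C_1$ that depends only on $D$ and $\epsilon$. If $\delta$ is small enough, this family is calibrated for every $v\in\mathcal V$.
\end{proposition}

\begin{proof}
Both $\psi_n$ and $\zeta$ are even in $x_h$ and odd in $x_3$, so $\psi_n\nabla\zeta$ is symmetric. By \eqref{Clebsch}, $\omega_n$ is divergence free and $u_n$ is the Leray projection of $\psi_n\nabla\zeta$, so $u_n$ is symmetric as well.

We will fix $n$, and drop it from $a_n,G_n,g_n$, and $E_n$. Define
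\begin{equation}
k(y,z)=\frac{R_n\,g(z)}{\delta\,g(Z_n)}\nabla\psi_n(X_n(y,\tau),\tau),\qquad w(y,z)=\frac{g(Z_n)}{g(z)}\nabla\zeta(X_n(y,\tau),\tau),
\end{equation}
so that $\omega_n\circ X_n=\frac\delta{R_n}k\times w$. Along a trajectory, the gradient of a transported scalar is $(\nabla X)^{-T}$ applied to its value at $\tau=0$, so its $\tau$ derivative is $(\nabla v)^T$ times itself. Since $g'=a_{33}g$, this gives
\begin{align}
\partial_zk&=\left(a^T+a_{33}I_3\right)k+E^Tk,&k(y,1)&=\nabla\Psi_n(y), \label{kEquation}\\
\partial_zw&=\left(a^T-a_{33}I_3\right)w+E^Tw,&w(y,Z_n)&=e_3. \label{wEquation}
\end{align}
If $E$ were zero, the solutions would be $k=gG\nabla\Psi_n$ and $w=e_3$. The unperturbed propagator of \eqref{kEquation}, towards larger $z$, satisfies \eqref{aDecay}. The unperturbed propagator of \eqref{wEquation}, towards smaller $z$, has norm at most one, because the symmetric part of $a^T-a_{33}I_3$ is nonnegative by \eqref{aBounds}. Neither propagator depends on $y$. We apply Duhamel's formula and Gr\"onwall's inequality to $z^{1+2\beta}k$ and to $w$ in the Banach algebra $C^\gamma(\mathcal A)$. By Lemma \ref{AlmostLinear}, the result is
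\begin{equation}
z^{1+2\beta}\left\|k-gG\nabla\Psi_n\right\|_{C^\gamma(\mathcal A)}+\|w-e_3\|_{C^\gamma(\mathcal A)}\leq C\sqrt\delta .
\end{equation}
Combining this with \eqref{GDecay}, we find that
\begin{align}
\|k\times w\|_{C^\gamma(\mathcal A)}&\leq Cz^{-1-2\beta}, \label{LagrangianSize}\\
\left\|k\times w-gG\nabla\Psi_n\times e_3\right\|_{C^\gamma(\mathcal A)}&\leq C\sqrt\delta . \label{LagrangianError}
\end{align}

The support condition in \eqref{Shell} follows from \eqref{Distortion}. For the H\"older bound, let $U$ be the image of the interior of $\mathcal A$ under $X_n(\cdot,\tau)$. The inverse of $X_n$ has gradient at most $z^K/r_n$ on $U$. If the segment from $x$ to $x'$ lies in $U$, then \eqref{LagrangianSize} gives
\begin{equation}
|\omega_n(x)-\omega_n(x')|\leq C\frac\delta{R_n}z^{-1-2\beta}\left(\frac{z^K|x-x'|}{r_n}\right)^\gamma .
\end{equation}
Suppose instead that the segment leaves $U$. Since $\omega_n$ has compact support in $U$, an endpoint lying in $U$ is joined, by a piece of the segment inside $U$, to a zero of $\omega_n$. The same bound then holds for $|\omega_n(x)|$ and $|\omega_n(x')|$ separately. This proves \eqref{Shell}.

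We now turn to \eqref{Calibrated}. By \eqref{ShellSup} and the bound on $B'$,
\begin{equation}
|\nabla u_n(0,\tau)|+\left|\delta R_nB'(R_n+\tau)\right|\leq C\delta W_n\left(z^{-\beta/2}+z^{\beta-1}\right).
\end{equation}
Hence there is a number $Z$, depending only on $D$ and $\epsilon$, such that \eqref{Calibrated} holds whenever $z\geq Z$.

Suppose that $z\leq Z$, and let $Y=X_n/r_n$. Then
\begin{equation}
\partial_z\nabla Y=-(a+E)\nabla Y,\qquad\partial_zG^{-T}=-aG^{-T},
\end{equation}
and both matrices equal $I_3$ at $z=1$. By Lemma \ref{AlmostLinear}, we have $|\nabla Y-G^{-T}|\leq C\sqrt\delta$ on $\mathcal A$. The map $Y(y)-G^{-T}y$ is odd, so integrating along a half circle from $-y$ to $y$ shows that $|Y(y)-G^{-T}y|\leq C\sqrt\delta$. We will compare the rescaled shell with the model shell \eqref{ModelShell}, that is,
\begin{equation}
\Omega(x)=\frac{R_n}\delta\,\omega_n(r_nx,\tau)\qquad\text{with}\qquad\Omega^0(x)=gG(\nabla\Psi_n)(G^Tx)\times e_3 .
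\end{equation}
Because $z\leq Z$, both are supported in $\{|x|\leq C\}$ and have $C^\gamma$ seminorm at most $C$. Applying \eqref{Compare} with $\tilde Y(y)=G^{-T}y$, and using \eqref{LagrangianError}, we obtain $\|\Omega-\Omega^0\|_{L^\infty}\leq C\delta^{\gamma/2}$. By interpolation, $[\Omega-\Omega^0]_{\gamma/2}\leq C\delta^{\gamma/4}$. The estimate \eqref{Potential}, with the exponent $\gamma/2$, now gives
\begin{equation}
\left|\frac{R_n}\delta\nabla u_n(0,\tau)-\mathcal K_G\Psi_n(z)\right|\leq C\delta^{\gamma/4}.
\end{equation}
If $\delta$ is small enough, the right side is at most $\frac{\beta\eta}{16}Z^{-1-\beta}$. Together with Corollary \ref{Feedback}, this yields
\begin{equation}
\left|\frac{R_n}\delta\nabla u_n(0,\tau)-H_{R_n}(z)\right|\leq\frac{\beta\eta}8z^{-1-\beta}.
\end{equation}
In view of \eqref{Target}, this is exactly \eqref{Calibrated}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Prescribed}]
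Fix $\delta$ so small that Corollary \ref{Nonempty} and Proposition \ref{Transported} hold, and that Proposition \ref{Sum} holds with the constant $C_1$ from Proposition \ref{Transported}. Then
\begin{equation}
\mathcal F(v)=\sum_{n\geq0}\nabla\times(-\Delta)^{-1}\omega_n
\end{equation}
maps the nonempty, closed, convex set $\mathcal V$ into itself.

We claim that $\mathcal F$ is continuous and has relatively compact image. By \eqref{ShellSup}, the series converges uniformly with respect to $v$. The Biot-Savart operator is bounded in the uniform norm on fields supported in a fixed ball. It is therefore enough to prove the claim for each of the maps $v\mapsto\omega_n$, in the uniform norm. If a sequence converges in $\mathcal V$, then its gradients converge locally uniformly away from the origin. Consequently $G_n$ converges in $\mathcal G$, and $\Psi_n$ converges by Corollary \ref{Feedback}. The functions $X_n$, $k$, and $w$ then converge uniformly, by continuous dependence for ordinary differential equations, and so does $\omega_n$, by \eqref{Shell} and \eqref{Compare}. This proves continuity. For fixed $n$, the functions $X_n$, $k$, and $w$ are Lipschitz in $\tau$, uniformly with respect to $v$. Using \eqref{Shell} and \eqref{Compare} again, we see that the fields $\omega_n$, for $v\in\mathcal V$, are bounded and equicontinuous in $(x,\tau)$. The Arzel\`a-Ascoli theorem gives compactness.

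By the Schauder fixed point theorem, there exists $u\in\mathcal V$ with $\mathcal F(u)=u$. Its vorticity $\omega=\sum_n\omega_n$ is supported in a fixed ball. We will check that $u$ is a classical solution for $\tau>0$. By \eqref{Shell} and \eqref{ShellSup},
\begin{equation}
\|\omega_n\|_{L^\infty}+r_n^\gamma[\omega_n]_\gamma\leq CW_n\leq C\tau^{-1-\beta}r_n^{\beta\delta}.
\end{equation}
Let $\alpha=\beta\delta/2$, which is less than $\gamma$. By interpolation, each $\omega_n$ is continuous in time with values in $C^\alpha$, and $\|\omega_n\|_{C^\alpha}\leq C\tau^{-1-\beta}r_n^\alpha$. We sum over $n$, apply \eqref{Potential} with the exponent $\alpha$, and return to the variable $t=T-\tau$, to find that $u\in C\left([0,T);C^{1,\alpha}\cap H^1\right)$.

Let $\Phi_t$ be the flow of $u$ starting from $t=0$. The functions $\psi_n$ and $\zeta$ are transported by this flow, and $F^{-T}\xi\times F^{-T}\xi'=F(\xi\times\xi')$ whenever $\det F=1$. Each $\omega_n$, and hence also their sum, therefore satisfies Cauchy's formula
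\begin{equation}
\omega(\Phi_t(x),t)=\nabla\Phi_t(x)\,\omega(x,0).
\end{equation}
Pairing this with a test field evaluated at $\Phi_t(x)$ and differentiating in $t$ shows that $\partial_t\omega+(u\cdot\nabla)\omega=(\omega\cdot\nabla)u$ in the sense of distributions. Since $u$ is the Biot-Savart velocity of $\omega$, it solves the Euler equation.

Finally, let $r_*=(\eta/K)^{1/\delta}$. The estimate \eqref{MatrixInside} follows from \eqref{InnerRegion}, and extends to $x=0$ by continuity. The bound $|\nabla u|\leq K/R(x)$ shows that, uniformly in time, $\nabla u$ is bounded on $\{|x|\geq r_*\}$ and $\omega$ is bounded in $L^1$. Since $\omega$ is supported in a fixed ball, \eqref{Outside} follows from the Biot-Savart law.
\end{proof}

\section{Consequences for criteria on the eigenvalues of the strain}

We now have everything that is needed for the theorems in the introduction. We will start with the main result.

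\begin{proof}[Proof of Theorem \ref{IntroSpectrum}]
Apply Proposition \ref{Rotation} and then Theorem \ref{Prescribed}, each with $\epsilon/2$. Taking symmetric parts in \eqref{MatrixInside} gives $|\rho S-D(\log\rho)|\leq\epsilon/2$. The ordered eigenvalues of a symmetric matrix are $1$-Lipschitz in the operator norm, so \eqref{SpectrumInside} follows.

In particular, $|\nabla u|\geq|\lambda_1|\geq1/\rho$ for $|x|\leq r_*$. With $q=3/\delta$, monotone convergence gives
\begin{equation} \label{LqBlowup}
\liminf_{t\to T}\int_{|x|\leq r_*}|\nabla u(x,t)|^q\,dx\geq\int_{|x|\leq r_*}\frac{dx}{|x|^3}=+\infty .
\end{equation}
By the Calder\'on-Zygmund inequality, $\|\omega(\cdot,t)\|_{L^q}\to+\infty$. The same is true for all larger exponents, because $\omega$ is supported in a fixed ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IntroNegative}]
Apply Theorem \ref{IntroSpectrum} with $(\sigma_1,\sigma_2,\sigma_3)=(-2,-2,4)$ and $\epsilon=1$. Then $\lambda_2\leq-1/\rho$ for $|x|\leq r_*$, and so $\lambda_2^+\leq M(1+|x|)^{-3}$ on all of $\R^3\times[0,T)$.
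\end{proof}

The same argument rules out every frame independent criterion on the strain that ignores an open set of shapes.

\begin{corollary}[No open set of shapes is safe] \label{Cone}
Let $\Gamma$ be a nonempty open cone in the space of symmetric, trace free matrices that is invariant under conjugation by rotations. Let $\varphi$ be a continuous function on this space that vanishes on $\Gamma$. Then there is a classical solution of the Euler equation that blows up at a finite time $T$, and for which $\varphi(S)$ is bounded on $\R^3\times[0,T)$.
\end{corollary}

\begin{proof}
The cone contains a matrix whose smallest eigenvalue is $-2$. Apply Theorem \ref{IntroSpectrum} with the $\sigma_i$ equal to the eigenvalues of this matrix. If $\epsilon$ is small, then $S\in\Gamma$ for $|x|\leq r_*$, and $S$ is bounded elsewhere.
\end{proof}

Examples include $\varphi=(\lambda_2-\theta\lambda_1)^+$ for any $\theta<1$, and $\varphi=(|\lambda_2|-\theta\lambda_3)^+$ for any $\theta>0$. Next we will pass to smooth solutions.

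\begin{proof}[Proof of Theorem \ref{IntroSmooth}]
Let $u$ be the solution in the proof of Theorem \ref{IntroNegative}, and let $q=3/\delta$. Fix $T'<T$, and let $A$ be the supremum of $|\nabla u|$ on $\R^3\times[0,T']$. Let $u^j$ be the smooth solution of the Euler equation whose data is the mollification of $u(\cdot,0)$ at scale $1/j$. Mollification does not increase the $C^{1,\alpha}$ or the $H^1$ norm.

Consider any interval $[0,t_j]\subset[0,T']$ on which $u^j$ exists and $|\nabla u^j|\leq A+1$. On this interval the vorticity equation and \eqref{Potential} give $[\nabla u^j]_\alpha\leq Ce^{C(A+1)}[\omega(\cdot,0)]_\alpha$, with $C$ depending only on $\alpha$. The energy estimate for the difference gives $\|u^j-u\|_{L^2}\leq e^{A}\|u^j(\cdot,0)-u(\cdot,0)\|_{L^2}$. By interpolation, $\|\nabla u^j-\nabla u\|_{L^\infty}$ tends to zero as $j\to\infty$, uniformly on such intervals. A continuity argument and the Beale-Kato-Majda criterion now show that $u^j$ is smooth on $[0,T']$ for large $j$, and that $\nabla u^j\to\nabla u$ uniformly on $\R^3\times[0,T']$.

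Constantin \cite{Constantin} proved that if a solution of the Euler equation with data in $H^5(\R^3)$ is regular on $[0,T']$, then so is the solution of the Navier-Stokes equation with the same data and small viscosity, and it converges to the Euler solution in $L^\infty\left([0,T'];H^3\right)$ as $\nu\to0$. We can therefore choose $j$, and then $\nu_0$, so that for $0\leq\nu\leq\nu_0$ the gradient of the solution with data $u^j(\cdot,0)$ differs from $\nabla u$ by at most one on $\R^3\times[0,T']$. For these solutions, $\lambda_2^+$ is bounded independently of $T'$. By \eqref{LqBlowup} and the Calder\'on-Zygmund inequality, the $L^q$ norm of their vorticity at time $T'$ exceeds $N$ if $T'$ is close enough to $T$.
\end{proof}

The rotation of the strain in our construction breaks axial symmetry. The following elementary observation shows that without swirl this cannot be avoided: in that setting \eqref{EnstrophyBound} does hold with $L^\infty$ in place of $L^2$.

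\begin{proposition}[The criterion holds for axisymmetric flows without swirl] \label{Axisymmetric}
Let $u$ be a classical solution of the Euler equation on $[0,T)$ that is axisymmetric without swirl. Then for all $0\leq t<T$,
\begin{equation}
\|\omega(\cdot,t)\|_{L^\infty}\leq\left\|\omega^0\right\|_{L^\infty}\exp\left(\int_0^t\|\lambda_2^+(\cdot,t')\|_{L^\infty}\,dt'\right).
\end{equation}
In particular, if \eqref{Criterion} holds, then $u$ can be continued past $T$.
\end{proposition}

\begin{proof}
We will use cylindrical coordinates, with $r=|x_h|$. At a fixed time, the function $f=u_r/r$ extends continuously to the axis and tends to zero at infinity. If $\sup f>0$, then the supremum is attained at some point $x_0$. We claim that $e\cdot S(x_0)e=f(x_0)$ for every horizontal unit vector $e$. If $x_0$ is on the axis, this follows from symmetry. Otherwise $\partial_rf(x_0)=0$, so at $x_0$ we have $S_{rr}=\partial_ru_r=u_r/r=S_{\theta\theta}$, while $S_{r\theta}=0$ because there is no swirl. This proves the claim, and the min-max principle then gives $\lambda_2(x_0)\geq f(x_0)$. In all cases,
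\begin{equation}
\frac{u_r}r\leq\|\lambda_2^+\|_{L^\infty}.
\end{equation}
Along a trajectory off the axis $|\omega|/r$ is constant, and the derivative of $\log r$ is $u_r/r$. This gives the estimate, and the last statement follows from the Beale-Kato-Majda criterion.
\end{proof}

It is instructive to compare Theorem \ref{IntroSpectrum} with the toy model for the strain studied in \cite[Section 6]{Miller},
\begin{equation}
\partial_tS+S^2-\frac13\tr\left(S^2\right)I_3=0 .
\end{equation}
In that model, solutions with $\lambda_1=\lambda_2$ decay. All other solutions blow up, and the ratios of their eigenvalues converge to those of $(T-t)^{-1}\diag(-2,1,1)$. This explicit solution is the borderline case of the size condition in \eqref{SigmaConditions}. The Euler equation, however, makes no such selection of a shape. At the origin our solutions have zero velocity and zero vorticity, so the only term of the strain equation missing from the model is the trace free part of the pressure Hessian. Theorem \ref{IntroSpectrum} shows that this nonlocal term can sustain blowup arbitrarily close to the very shape that decays in the model.

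We will close with two questions that remain open. The first is whether \eqref{Criterion} with $|\lambda_2|$ in place of $\lambda_2^+$ is a continuation criterion. Our method makes $|\lambda_2|$ an arbitrarily small fraction of $|S|$ near the singularity, but does not make it integrable in time. The second is whether Theorem \ref{IntroNegative} holds with smooth initial data. The smooth singularities in \cite{ABC} are built from nested shear waves, each much stronger than the last. Formally, once such a wave dominates its background, $\lambda_2$ is close to the logarithmic growth rate of its shear. We therefore expect the integral in \eqref{Criterion} to diverge for those solutions, although this is only a heuristic. A smooth counterexample would need to amplify the strain without ever allowing a single growing shear to dominate, as the weak shells in this paper do.

\end{document}
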